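# Brauer's inequality for blocks in characteristics three and five

Claude

*Autonomous unpublished manuscript*

**Abstract:** Richard Brauer asked whether the number of ordinary irreducible characters in a $p$-block of a finite group is at most the order of its defect group. We give a positive answer, for all finite groups, when $p=3$ and when $p=5$. The first half of the proof extends the $k(GV)$-theorem to linear groups of order divisible by $p$. The second half reduces the general case to a property of quasi-simple groups and their automorphisms, and establishes this property. It relies on the recent proof of Alperin's weight conjecture, by which the *folded Frobenius category* of a block determines its number of characters.

## 1. Introduction

**1.1.** Fix a prime $p$ and a large enough $p$-modular system $(\mathcal K,\mathcal O,k)$, with $k$ algebraically closed. If $b$ is a block of a finite group $G$ with defect group $P$, we write $\mathbf k(b)$ for its number of ordinary irreducible characters. Brauer's conjecture states that $\mathbf k(b)\le |P|$.

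The general bound of Brauer and Feit [3] is quadratic in $|P|$. For $p$-solvable groups, Nagao [30] reduced the conjecture to the $k(GV)$-problem, whose solution was completed in [13]. Malle [26] showed that no block of a quasi-simple group is a minimal counterexample if $p\ge5$, nor is any principal $3$-block of such a group. However, the literature contains no reduction of the conjecture to simple groups (see [28]).

**1.2.** Let $\mathcal F$ be the *Frobenius $P$-category* (the fusion system) of $b$. For each *selfcentralizing* (centric) subgroup $Q$ of $P$, the block defines a Külshammer–Puig class $\alpha\in H^2(\mathrm{Out}_{\mathcal F}(Q),k^*)$. These classes are compatible along chains of subgroups. This is part of Puig's *folded structure* [34, Theorem 11.32], which he shows in [35] to come from a regular central $k^*$-extension.

By [33, Theorem 1.1], the number of simple modules in any block equals its number of conjugacy classes of weights. Consequently [19, §1]
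$$\mathbf k(b)=\sum_{Q}\ \sum_{u}z\big(k_\alpha \mathrm{Out}_{\mathcal F}(Q)_u\big).\tag{1.2.1}$$
Here $Q$ runs over the $\mathcal F$-classes of selfcentralizing subgroups, $u$ runs over the $\mathrm{Out}_{\mathcal F}(Q)$-orbits in $Z(Q)$, and $z$ counts the simple projective modules. Kessar, Linckelmann, Lynd and Semeraro conjecture that this sum is always at most $|P|$ [19, Conjecture 2.1]. Our main result settles the case of blocks for two primes.

**Theorem 1.3.** *If $p\in\{3,5\}$, every block $b$ of a finite group, with defect group $P$, fulfills $\mathbf k(b)\le|P|$.*

**1.4.** One special case has to be treated first. Robinson points it out as open in [36], and it is a form of the non-coprime $k(GV)$-problem studied in [14], [17], [18] and [24]. We write $\mathbf k(G)$ for the number of conjugacy classes of $G$.

**Theorem 1.5.** *Let $p\in\{3,5\}$. If a finite group $H$ acts faithfully on a finite $\mathbb F_p$-vector space $V$, then $\mathbf k(V\rtimes H)\le |V||H|_p$. More generally, $\mathbf k(G)\le|G|_p$ whenever $C_G(O_p(G))\le O_p(G)$.*

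**1.6.** From now on $p\in\{3,5\}$; we make no claim for the other primes. Both theorems use the classification of finite simple groups, and the $p$-solvable case of Theorem 1.5, which is the result of [30] and [13]. Theorem 1.3 also depends on the recent preprint [33], through 1.2.1, in Lemma 5.1 and Proposition 5.4. Theorem 1.5 does not.

The use of invariant classes in §2 goes back to Gallagher [12] and Keller [18], and the first reductions in 4.1 go back to [24]. The character counts in §6 follow Olsson and Malle [26]. Class numbers of individual groups are taken from [6], or from the known formulas for classical groups.

## 2. Commuting pairs

**2.1.** Let a finite group $Y$ act on a finite set $\Omega$, and let $X\trianglelefteq Y$ and $g,h\in Y$. Set
$$\mathbf k(X,\Omega;g,h)=\frac1{|X|}\sum_{(x,y)}|\Omega^{\langle x,y\rangle}|,$$
where $(x,y)$ runs over the commuting pairs in $Xg\times Xh$. We omit $g$ or $h$ when they are trivial, and $\Omega$ when it is a point.

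Thus $\mathbf k(X,\Omega;g)$ counts the $X$-orbits of pairs $(x,\omega)$ with $x\in Xg$ and $x\omega=\omega$. The number $\mathbf k(X,\Omega)$ also counts the $X$-orbits of pairs $(\omega,\chi)$ with $\chi\in\mathrm{Irr}(X_\omega)$; we call these orbits the *simple objects*. In particular, $\mathbf k(V\rtimes H)=\mathbf k(H,\mathrm{Irr}(V))$.

The $X$-invariant functions of the pairs $(x,\omega)$ have a basis indexed by the $g$-stable simple objects. If $h$ commutes with $g$ modulo $X$, it acts monomially on this basis, with trace $\mathbf k(X,\Omega;g,h)$. Hence this number is at most the number of $\langle g,h\rangle$-stable simple objects, and
$$\mathbf k(X,\Omega;g,h)\le \mathbf k(X,\Omega;w)\le\mathbf k(X,\Omega)\qquad(w\in\langle g,h\rangle).\tag{2.1.1}$$

With $T=Y/X$, and $[T]$ a set of representatives of its classes, we have
$$\mathbf k(Y,\Omega)=\frac1{|T|}\sum_{g,h\in T,\ gh=hg}\mathbf k(X,\Omega;g,h)\ \le\sum_{g\in[T]}\mathbf k(X,\Omega;g).\tag{2.1.2}$$
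Suppose that $X\le X'\le Y$ and that $u\in Y$ normalizes $X'$. In the last sum, all the classes meeting $X'u/X$ may then be replaced by the single term $\mathbf k(X',\Omega)$, since the corresponding pairs form at most $\mathbf k(X',\Omega;u)$ orbits. We say that these classes are *covered* by $X'u$.

If $\Omega=\Omega'\times\Omega''$, and $M\le X$ is normal in $Y$ and acts trivially on $\Omega'$, summation over the cosets of $M$ gives
$$\mathbf k(X,\Omega;g,h)\le\mathbf k(X/M,\Omega';g,h)\cdot\max_{x\in Xg,\ y\in Xh}\mathbf k(M,\Omega'';x,y).\tag{2.1.3}$$
Finally, for any $Y'\le Y$, it follows from [12] that
$$\mathbf k(Y,\Omega)\le|Y:Y'|\,\mathbf k(Y',\Omega)\quad\text{and}\quad \mathbf k(Y')^2\le|Y|\,\mathbf k(Y).\tag{2.1.4}$$

**2.2.** Let $\kappa(X)$ be the product of the numbers $\max(1,\mathbf k(S)/|S|_p)$ over the composition factors $S$ of $X$. Then $\mathbf k(X)\le\kappa(X)|X|_p$ and $\kappa(X)\le|X|_{p'}$.

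A primitive permutation group $T$ of degree $n$ fulfills
$$\kappa(T)\le4^{n-1},\qquad\text{and}\qquad \kappa(T)\le 2^np^{-3/2}\ \text{ if $T$ is not $p$-solvable}.\tag{2.2.1}$$
This is direct if $T\ge A_n$. Otherwise $|T|<3^n$, and $|T|\le2^{n-1}$ apart from $24$ listed groups [27, Corollaries 1.2 and 1.4]. For the second bound we use $\kappa(T)\le|T|/12$, and check the listed groups directly.

**2.3.** Suppose that $H$ acts on a set $\Omega=\prod_{i=1}^n\Omega_i$ and on a group $\prod_{i=1}^n H_i$, where $H_i$ acts on $\Omega_i$. Suppose that it permutes the factors of both compatibly, through $T=H/K\le S_n$. Suppose also that $K$ is embedded in $\prod H_i$, compatibly with these actions and with subnormal projections.

For commuting $g,h\in T$, we apply 2.1.3 to one orbit $O$ of $\langle g,h\rangle$ after another and get
$$\mathbf k(K,\Omega;g,h)\le\prod_O\mathbf k(K_O,\Omega_O;x_O,y_O).\tag{2.3.1}$$
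Here $\Omega_O=\prod_{i\in O}\Omega_i$, the group $K_O\le\prod_{i\in O}H_i$ has subnormal projections, $\prod_O|K_O|=|K|$, and $x_O,y_O$ lift $g,h$.

Let $\theta_i$ be positive numbers, constant on the $T$-orbits. Suppose that we always have
$$\mathbf k(K_O,\Omega_O;x_O,y_O)\le p^{1-|O|}\,|K_O|_p\prod_{i\in O}\theta_i.\tag{2.3.2}$$
Then 2.1.2 yields
$$\mathbf k(H,\Omega)\le p^{-n}\,\mathbf k(T,\mathbb F_p^n)\,|K|_p\prod_i\theta_i.\tag{2.3.3}$$

**Lemma 2.4.** *(i) Inequality 2.3.2 holds if every subnormal subgroup $Y$ of each $H_i$ fulfills $\mathbf k(Y,\Omega_i)\le\theta_i|Y|_p$ and $\mathbf k(Y)\le\theta_i|Y|_p/p$.*

*(ii) If $x$ is transitive on $O$, then $\mathbf k(K_O;x)\le\kappa(H_i)|K_O|_p$ for $i\in O$.*

**Proof:** (i) Set $M_i=K_O\cap H_i$ and $M=\prod_{i\in O} M_i$. A pair that is transitive on $O$ stabilizes at most $\mathbf k(M_i,\Omega_i)\le\theta_i|M_i|_p$ simple objects of $(M,\Omega_O)$. Moreover, $K_O/M_i$ has a subnormal series with $|O|-1$ factors, each isomorphic to a subnormal subgroup of $H_i$. Hence
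$$\mathbf k(K_O/M)\le\mathbf k(K_O/M_i)\le(\theta_i/p)^{|O|-1}|K_O/M_i|_p,$$
and 2.1.3 applies.

(ii) Transport a chief series of $H_i$ to the other factors, and intersect the products with $K_O$. We may take this series stable under the stabilizer of $i$ in $H$, its factors being characteristically simple. Consider a layer $B$ of $K_O$ coming from a factor $B_i$ of this series.

If $B_i$ is abelian, any $x'\in K_Ox$ has at most $\min(|B|,|B_i|)$ fixed points on $B$. If $B_i=S^v$ is not abelian, then $B$ is a direct power of $S$, on whose factors $x'$ has at most $v$ orbits. In both cases $\mathbf k(B;x')\le\kappa(B_i)|B|_p$, and 2.1.3 applies again. ∎

## 3. Primitive linear groups

**3.1.** Let $H\le GL(W)$ be irreducible and primitive over $\mathbb F_p$, so that its normal subgroups act homogeneously. Let $J$ be a maximal abelian normal subgroup; it spans a field. A *factor* of $H$ is a subgroup $N\le C_H(J)$ that is minimal among the nonabelian normal subgroups of $H$. If there is no factor, then $|H|\le f(p^f-1)$ with $p^f\le|W|$.

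For a factor $N$, the center is cyclic and $N/Z(N)$ is a chief factor of $H$. As usual, there are two possibilities:

- $N$ is a central product of $t$ quasi-simple groups with the same simple quotient $S$;
- $N$ is an $\ell$-group of symplectic type, of exponent $\ell$ or $4$, with $|N:Z(N)|=\ell^{2a}$.

Set $C=C_H(N)$ and $\bar H=H/C$. We have $W=U\otimes_{\mathbb F_r}M$, where $U$ is an absolutely irreducible $\mathbb F_rN$-module of dimension $d\ge2$ and $M$ is a faithful $\mathbb F_rC$-module of dimension $m$. Moreover, $\bar H\le P\Gamma L(U)$.

For $y\in\bar H$ of odd prime order, let $\nu(y)$ be the codimension of its largest eigenspace on $U\otimes\bar{\mathbb F}_r$ if $y$ is linear, and $2d/3$ otherwise. Let $\nu$ be the minimum of these numbers. Then
$$|W^x|\le r^{-m\nu}|W|\quad\text{for every $x\in H$ lifting such a $y$.}\tag{3.1.1}$$

Let $\mathbf k'(\bar H)$ be the number of classes of elements whose order is not a power of $2$. We say that $\bar H$ is *small* if
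$$\mathbf k'(\bar H)<|\bar H|_p,\qquad\text{or}\qquad 2\mathbf k'(\bar H)\le r^\nu|\bar H|_p\ \text{ and }\ r^\nu\ge p^2.$$

**Lemma 3.2.** *Let $U$ be a faithful absolutely irreducible module, of dimension $d$ over $\mathbb F_r$, for a quasi-simple group with simple quotient $S$. Set $\kappa_1=\kappa(\mathrm{Aut}\,S)$. Then $2\kappa_1\le r^{d/2}$, and $\kappa_1\le r$ if $d=3$. If $p$ divides $|S|$ and $d\ge3$, every almost simple group $\bar H\le P\Gamma L(U)$ with socle $S$ is small.*

**Proof:** We use three known facts.

- A simple group of Lie type, of rank $n$ over $\mathbb F_q$, has at most $27.2\,q^n$ classes [11].
- We have $d\ge d_0$, where $d_0$ is the lower bound of [22, §5.3]. In the defining characteristic, $|U|\ge q^{d_0}$ with $d_0$ as in [22, §5.4].
- For $y\in\mathrm{Aut}\,S$ of odd prime order, $\langle S,y\rangle$ is generated by $\beta$ conjugates of $y$ [16]. Here $\beta=2$ for $L_2(q)$ with $q\neq9$, $\beta$ is the natural dimension for the other classical groups, and $\beta=n+3$ for the exceptional groups. Hence $\nu\ge d/\beta$.

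If $d=3$, then $S$ is $A_5$, $A_6$, $A_7$, $L_2(7)$, or one of $L_2(q)$, $L_3(q)$, $U_3(q)$ in characteristic $p$. The inequality $\kappa_1\le r$ is then checked directly.

Let $S=L_2(q)$, where $q$ is the $f$-th power of a prime. Then $\mathbf k(S)|\mathrm{Out}\,S|\le(q+5)f$, and $2\kappa_1\le|U|^{1/2}$ follows. For the smallest groups we use that $|U|\ge p^6$ when $7$ divides $|S|$, and that $|U|\ge3^4$ when $p=3$ and $5$ divides $|S|$. For $q\ne9$ this proves smallness too, as $\nu\ge d/2$. For $S=A_6$ and $p=3$ we have $\mathbf k'(\bar H)\le5$.

For the other groups of Lie type in characteristic $p$, we have
$$\mathbf k(S)\,|\mathrm{Out}\,S|\le|S|_p\qquad\text{unless }S=U_3(3).\tag{3.2.1}$$
This follows from [11] and from the class numbers in rank at most $3$. For $U_3(3)$ we have $\mathbf k(\bar H)\le16$. So $\bar H$ is small, and $2\kappa_1=2|\mathrm{Out}\,S|_{p'}\le|U|^{1/2}$.

For all the remaining groups, $r^\nu\ge p^2$. Otherwise $r=p$ and $\nu=1$. Since $p-1$ is a power of $2$, some $y$ would lift to a transvection, and McLaughlin's theorem would make $S$ linear or symplectic over $\mathbb F_p$.

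The alternating and sporadic groups fulfill $2\kappa_1\le p^2$, except $J_1$ and $HS$ for $p=3$. In cross characteristic, we have $54.4\,q^n|\mathrm{Out}\,S|\le3^{\lceil d_0/\beta\rceil}$ except for the following groups, each given with its class number.

> $L_3(3)$: 12, $L_3(4)$: 10, $L_4(3)$: 29, $L_5(2)$: 27, $L_6(2)$: 60, $U_3(3)$: 14, $U_3(4)$: 22, $U_3(5)$: 14, $U_4(2)$: 20, $U_4(3)$: 20, $U_5(2)$: 47, $U_6(2)$: 46, $U_7(2)$: 238, $S_4(4)$: 27, $S_4(5)$: 34, $S_4(7)$: 52, $S_6(2)$: 30, $S_6(3)$: 74, $S_8(2)$: 81, $S_8(3)$: 278, $O_7(3)$: 58, $O_8^+(2)$: 53, $O_8^-(2)$: 39, $Sz(8)$: 11, $G_2(3)$: 23, $G_2(4)$: 32, ${}^3D_4(2)$: 35, ${}^2F_4(2)'$: 22, $F_4(2)$: 95.

In all these cases we get $2\kappa_1\le|U|^{1/2}$. When $p$ divides $|S|$, the listed groups also fulfill $2\kappa_1\le p^{\max(2,\lceil d_0/\beta\rceil)}$, except $L_3(4)$, $U_4(3)$, $U_5(2)$ and $O_8^+(2)$ for $p=5$.

For the six exceptions, in the order mentioned, $\mathbf k'(\bar H)$ is at most $13,39,25,61,47,67$. Each of these is at most $p^2|S|_p/2$. ∎

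**Proposition 3.3.** *Every factor fulfills $\kappa(\bar H)\le r^{2(d-1)}$. Assume that $\bar H$ is not $p$-solvable, that $d\ge3$, and that $N$ is not a $2$-group with $d=4$. Then $\kappa(\bar H)\le r^{d-2}$ and $\bar H$ is small.*

**Proof:** *Products of quasi-simple groups.* The case $t=1$ is Lemma 3.2. Let $t\ge2$, so that $d=d_1^t$. A linear element of odd prime order either acts nontrivially on a tensor factor that it normalizes, or permutes at least three factors cyclically. In both cases $\nu(y)\ge d_1^{t-1}$. The result follows from
$$2\kappa(\bar H)\le2\,t!\,(r^{d_1/2}/2)^t\le r^{d_1^{t-1}}.$$

Now let $N$ be an $\ell$-group, so that $d=\ell^a$. The group $X=\bar H/\mathrm{Inn}(N)$ acts irreducibly on $N/Z(N)$ by symplectic similitudes. This action is faithful, apart from a possible kernel of order $2$ when $\ell=2$ and $r=9$. Thus $|\bar H|\le\ell^{2a^2+3a+1}$.

*The case $\ell$ odd.* Here $r\equiv1\pmod\ell$, and taking a commutator with an element of $N$ gives $\nu\ge d(\ell-1)/2\ell$. The bound on $|\bar H|$ proves everything, except smallness for $d=5,9,27$.

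- For $d=5$ we have $r\ge81$ and $\kappa(X)\le14$.
- For $d=9$ we have $r=25$. The image of $X$ in $U_4(2).2$ contains $U_4(2)$, or lies in $2^4{:}S_5$ or $S_6\times2$. So $\kappa(X)\le64$.
- For $d=27$, 2.1.4 and [11] give $\mathbf k(X)<6\cdot10^6$.

In each case $2d^2\mathbf k(X)\le r^\nu|X|_p$.

*The case $\ell=2$.* We argue with $r=p$ and $X\le Sp_{2a}(2)$, since passing to $r=9$ more than offsets the kernel. The first assertion follows from $\kappa(\bar H)\le|\bar H|_{p'}$, except for $a=2$ and $p=3$, where we use $\kappa(X)\le20$.

Let $a\ge3$. If $[N/Z(N),y]$ has order $4$, then $y$ acts on a tensor factor of dimension $2$. Otherwise, in characteristic zero, its trace has absolute value at most $d/4$. In both cases $\nu(y)\ge d/2$. For $y$ of order $p$ the same bound holds, because $y$ acts on a tensor factor of dimension $2$ ($p=3$) or $4$ ($p=5$) with a single Jordan block.

Since $\mathbf k'(\bar H)\le2^{2a-2}\mathbf k'(X)$, smallness follows from
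$$\mathbf k'(X)/|X|_p\le2^{1-2a}p^{d/2}.\tag{3.3.1}$$
For $p=3$ and $a=3,4,5,6$, the right-hand side exceeds $2.5$, $51$, $84000$ and $9\cdot10^{11}$. For $p=5$ and $a=3,4$, it exceeds $19$ and $3000$.

If $a=3$, then $X$ is almost simple with socle $L_2(7)$, $L_2(8)$, $U_3(3)$, $A_7$, $A_8$, $U_4(2)$ or $Sp_6(2)$. For these groups 3.3.1 holds, and $\kappa(X)\le4$ for $p=3$, while $\kappa(X)\le8$ for $p=5$.

Let $a\in\{4,5\}$. If $X$ is imprimitive, then either $X\le S_3\wr S_5$, or $X\le GL_a(2)\wr S_2$ with an irreducible nonsolvable group on each summand. If $X$ is primitive, then $F^*(X)$ is the product of a cyclic group of order $1$, $3$ or $5$ with a simple group or with $A_5^2$. The order $5$ occurs only for $X\le\Gamma U_2(4)$. For $a=4$ we obtain $\kappa(X)\le46$ if $p=3$, the extreme cases being $L_2(16)$ and $A_5^2$, and $\kappa(X)\le200$ if $p=5$. For $a=5$ we obtain $\kappa(X)\le10\cdot6^5$.

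For $a=6$ and $p=3$ we use $\mathbf k(X)^2\le|X||F(X)|$ [15]. As $O_{3'}(F(X))$ is abelian of odd order, its order is less than $2^{12}$. Hence $\mathbf k(X)/|X|_3<4\cdot10^{11}$. In all the remaining cases, 2.1.4 and [11] give $\mathbf k(X)\le6\cdot2^{a^2+a}$, which suffices.

Finally, $\kappa(\bar H)\le r^{d-2}$ follows from these bounds when $a\le5$, and from the order of $\bar H$ when $a\ge6$. ∎

**Corollary 3.4.** *If $H$ acts faithfully and completely reducibly on $V\neq0$, then $\kappa(H)\le(p-1)p^{-2}|V|^2$.*

**Proof:** By induction we may assume that $V$ is irreducible. If $H$ permutes $n\ge2$ summands primitively, we use induction and 2.2.1, noting that $p^2/(p-1)\ge4$. If $H$ is primitive without a factor, we use $f(p^f-1)\le(p-1)p^{2f-2}$. Otherwise
$$\kappa(H)=\kappa(C)\kappa(\bar H)\le(p-1)p^{-2}|M|^2r^{2(d-1)}\le(p-1)p^{-2}|V|^2.\qquad∎$$

## 4. Proof of Theorem 1.5

**4.1.** We prove that $\mathbf k(H,V)\le|V||H|_p$ for every faithful module $V$. This gives the first assertion, by duality. It also gives the second: if $Q=O_p(G)$, then $G/Q$ is faithful on $Q/\Phi(Q)$, and
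$$\mathbf k(G)\le|\Phi(Q)|\,\mathbf k\big(G/Q,\mathrm{Irr}(Q/\Phi(Q))\big).$$

Take a counterexample with $|V|$ minimal, and then with $|H|$ minimal. By [13] and [30], $H$ is not $p$-solvable. Replacing $V$ by the sum of its composition factors does not decrease any number of fixed points, and the kernel on this sum is $O_p(H)$. So 2.1.3 shows that $V$ is irreducible.

**4.2.** *$H$ is not primitive.* Otherwise, use the notation of 3.1 with $W=V$. The centralizer in $C_H(J)$ of all the factors is abelian, so we can choose a factor with $\bar H$ not $p$-solvable.

Set $\Theta=|W||C|_p$. Let $\varepsilon\le1$ be the maximum of $\mathbf k(C,W;y)/\Theta$ over the elements $y\in\bar H$ of odd prime order. We cover the $2$-elements by a Sylow $2$-subgroup of $\bar H$. By 2.1.1, 2.1.2 and minimality,
$$\mathbf k(H,W)\le\big(1+\varepsilon\,\mathbf k'(\bar H)\big)\Theta.$$
It thus suffices to prove that $\varepsilon\,\mathbf k'(\bar H)\le|\bar H|_p-1$.

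By minimality, $\mathbf k(C)\le\mathbf k(C,M)\le r^m|C|_p$. So 3.1.1 gives
$$\varepsilon\le\min(r^m,|C|)\,r^{-m\nu}.\tag{4.2.1}$$
As a $C$-module, $W=M^d$. For $1\ne c\in C$, the group $C_C(c)$ has at most $(|M|/r)^{d-1}$ times as many orbits on $W^c$ as on $M^c$. Bounding $\mathbf k(C,W)$ in this way, we get
$$\varepsilon\le|C|^{-1}+r^{-d}+r^{1-d}.\tag{4.2.2}$$
If $m=1$, then $C$ consists of scalars, and the definition gives $\varepsilon\le r^{-\nu}+(r-2)r^{-d}$. Consequently,
$$\varepsilon\le r^{-\nu}+r^{2-d}/8\qquad\text{whenever }r^\nu\ge p^2.\tag{4.2.3}$$
Indeed, for $m\ge2$ we use 4.2.1 if $\nu\ge2$ or $|C|\le r$, and 4.2.2 otherwise.

Suppose that the hypotheses of Proposition 3.3 hold. Then either $\mathbf k'(\bar H)<|\bar H|_p$, or 4.2.3 gives $\varepsilon\,\mathbf k'(\bar H)\le\frac58|\bar H|_p$. Both suffice.

If $N$ is a $2$-group with $d=4$, then $X$ induces $A_5$, $S_5$, $A_6$ or $S_6$ on $N/Z(N)$, and $X\le S_5$ if $r=3$. We have $\nu\ge2$, and $\mathbf k'(\bar H)\le12,20,40$ for $r=3,5,9$ respectively. So 4.2.3 suffices.

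Let $d=2$. Then $S=L_2(r)$ with $r=p^f$, or $S=A_5$ with $r=9$.

- For $r\ge25$, 4.2.1 and 4.2.2 give $\varepsilon\le r^{-1/2}+r^{-1}+r^{-2}$, and $\mathbf k(\bar H)\le(r+5)f$ suffices.
- For $S=L_2(r)$ with $r\in\{5,9\}$, we have $\mathbf k'(\bar H)<r$.
- For $S=A_5$ and $p=3$, the classes of $\bar H$ are covered by a Sylow $2$-subgroup, a Sylow $5$-subgroup and one coset of a $2$-subgroup. Thus $\mathbf k(H,W)\le3\Theta$.

**4.3.** *Let $H_1\le GL(W)$ be primitive and not $p$-solvable, with $|W|<|V|$. Then $\mathbf k(Y)\le|W||Y|_p/p$ for every subnormal subgroup $Y$ of $H_1$.*

Choose a factor as in 4.2. By minimality, $\mathbf k(Y)\le|M|\kappa(\bar H_1)|Y|_p$. So it suffices that $\kappa(\bar H_1)\le r^{m(d-1)}/p$. By §3 this holds, unless $m=1$ and we are in one of the following three cases.

- $d=2$ and $r=5$. Then $Y$ is scalar or contains $SL_2(5)$, and $\mathbf k(Y)\le24$.
- $d=2$ and $r=9$. Then $Y$ is scalar or contains $N$. In the latter case $\mathbf k(Y)\le8\cdot7$ if $S=A_5$, and $\mathbf k(Y)\le8\cdot13$ if $S=A_6$.
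- $N$ is a $2$-group, $d=4$ and $r=p$. If $Y\le NC$, then $\mathbf k(Y)\le17$ for $p=3$ and $\mathbf k(Y)\le64$ for $p=5$. Otherwise $p$ divides $|Y|$. Every class of the image of $Y$ in $X$ then lifts to at most $4$ classes of $YC/C$, except the class of transvections, which lifts to at most $8$. So $\mathbf k(Y)\le64$ for $p=3$ and $\mathbf k(Y)\le192$ for $p=5$.

All these bounds suffice.

**4.4.** Let $H$ permute transitively $n\ge3$ summands $V_i$ of $V$, and use the notation of 2.3, with $H_i$ the group induced on $V_i$. If $x$ is transitive on a set $O$ of $j\ge2$ summands, we claim that
$$\mathbf k(K_O,V_O;x)\le\gamma_j|V_O||K_O|_p,\qquad\gamma_2=\tfrac12,\quad\gamma_j=(p-1)p^{1-j}\ \ (j\ge3).\tag{4.4.1}$$

For $j\ge3$, the left-hand side is at most $|V_1|\,\mathbf k(K_O;x)$, and we apply Lemma 2.4(ii) and Corollary 3.4. For $j=2$, we may take $x$ to be a $2$-element by 2.1.1. Each $x$-stable simple object extends in at least two ways to $K_O\langle x\rangle$, and the theorem holds for this group acting on $V_O$.

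**4.5.** *If $T$ is primitive in 4.4, then it is $p$-solvable.* Suppose not. We show that the sum 2.1.2, divided by $|V||K|_p$, is at most $|T|_p$. Write $\pi(n)$ for the number of partitions of $n$.

If $T=S_n$, this quotient is at most $\prod_{j\ge2}(1-\gamma_j)^{-1}<2.89$. For $A_n$, the split classes add less than $0.04$.

Otherwise we cover the $2$-elements by a Sylow $2$-subgroup, which contributes $1$. Every other class contributes at most $\gamma_3^{s/3}$, where $s$ is the least number of points moved by an element of odd prime order. By [4, Corollary 2], either $s\ge n/2$, or $A_m^v\le T\le S_m\wr S_v$ with $m\ge5$, in a product action on subsets.

In the second case, $\mathbf k(T)\le2^{v-1}\pi(m)^v$ by [25]. Also $s\ge2m-4$ if $v=1$, and $s\ge2m^{v-1}$ if $v\ge2$. The total is less than $2$.

In the first case we use Maróti's bound $\mathbf k(T)\le\pi(n)$ for primitive groups [37]. For all $n$, the number $\pi(n)\gamma_3^{n/6}$ is less than $4$ if $p=5$, and less than $5$ if $p=3$. This leaves only $p=3$ with $|T|_3=3$.

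By Burnside's transfer theorem, $T$ then has a single class of elements $u$ of order $3$. If $R$ is a Sylow $2$-subgroup of $C_T(u)$, the coset $Ru$ covers the remaining $\{2,3\}$-elements and contributes $1$. The other classes contribute at most
$$(\pi(n)-2)\,\gamma_5^{\max(1,\,n/10)}<1.$$

**4.6.** Decompose $V$ into primitive summands, and take a maximal chain of block systems on the set of these summands.

Suppose that $H$ induces a $p$-solvable group $T$ on the summands. Then $H_1$ is not $p$-solvable, so 4.3 and Lemma 2.4(i) give 2.3.3 with $\theta_i=|V_i|$. Since $\mathbf k(T,\mathbb F_p^n)\le p^n|T|_p$, this is a contradiction.

Hence there are two consecutive systems in the chain such that $H$ induces a $p$-solvable group $T$ on the coarser one, $V=\bigoplus_{i=1}^nU_i$, but not on the finer one. The stabilizer of $U_1$ then induces a primitive group $T_1$, which is not $p$-solvable, on the $n_1\ge5$ finer summands of $U_1$. By 4.5, $n\ge2$. For a final contradiction it suffices to prove 2.3.2 with $\theta_i=|U_i|$.

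For $|O|=1$ this is minimality. Let $j=|O|\ge2$. The pair $x_O,y_O$ induces a regular abelian group on $O$; let $w\in\langle x_O,y_O\rangle$ induce an element of maximal order $e$. Let $K_0$ be the kernel of $K_O$ on the finer summands.

By Lemma 2.4(ii), $\mathbf k(K_O/K_0;w)\le\kappa(T_1)^{j/e}|K_O/K_0|_p$. All the cycles of an element of $K_Ow$ on the finer summands have lengths divisible by $e$. So 2.1.1, 2.1.3, 4.4.1 and 2.2.1 give
$$\frac{\mathbf k(K_O,U_O;x_O,y_O)}{|U_O||K_O|_p}\le\begin{cases}\big(\kappa(T_1)2^{-n_1}\big)^{j/2}\le p^{-3j/4}&\text{if }e=2,\\[2pt] \big(\kappa(T_1)\gamma_3^{\,n_1}\big)^{j/3}\le p^{-j}&\text{if }e\ge3.\end{cases}$$
If $e=2$ then $j\le4$. So both bounds are at most $p^{1-j}$, and Theorem 1.5 is proved. ∎

## 5. Frobenius categories of blocks

We denote by $O_p(\mathcal F)$ the largest normal subgroup of $\mathcal F$. It contains every abelian strongly closed subgroup [1, I.4.7]. We write $(Q,e_Q)$ for the Brauer pairs contained in a fixed maximal one.

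**Lemma 5.1.** *If $Q$ is normal in $\mathcal F$, the block $e_Q$ of $N_G(Q,e_Q)$ has defect group $P$ and has $\mathbf k(b)$ characters.*

**Proof:** Both blocks have the Frobenius category $\mathcal F$, and they have the same classes $\alpha$ at the selfcentralizing subgroups containing $Q$. For any selfcentralizing $R$, the automorphism group of the chain $R\le RQ$ maps onto $\mathrm{Aut}_{\mathcal F}(R)$, with a $p$-group as kernel. By compatibility, the class at $RQ$ determines the class at $R$. Now apply 1.2.1. ∎

**Lemma 5.2.** *Let $N\trianglelefteq G$. For a suitable block of $N$ covered by $b$, with Frobenius category $\mathcal E$ on $P\cap N$, we have $Z(O_p(\mathcal E))\le O_p(\mathcal F)$. If $G/N$ is abelian, we also have $Z(O_p(\mathcal F))\cap N\le O_p(\mathcal E)$.*

**Proof:** Set $Q=P\cap N$, and choose a maximal pair $(Q,f_Q)$ of $N$ with $e_Qf_Q\ne0$. Applying Brauer homomorphisms along subnormal chains, we get $e_Rf_R\neq0$ for all $R\le Q$.

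Hence, if $u,v\in Q$ are $\mathcal F$-conjugate, then $(u,f_u)$ and $(v,f_v)$ are $G$-conjugate. By the Frattini argument, $v$ is $\mathcal E$-conjugate to the image of $u$ under an automorphism of $\mathcal E$. So $Z(O_p(\mathcal E))$ is strongly closed in $\mathcal F$.

Suppose that $G/N$ is abelian and that $u,v$ are $\mathcal E$-conjugate. Then $(u,e_u)$ is conjugate to the twist of $(v,e_v)$ by a linear character of $G/N$. This twist fixes $b$, so after a conjugation it induces an automorphism of $\mathcal F$. We conclude in the same way. ∎

**5.3.** Assume that $O_p(\mathcal F)=1$, that $|P|>p^3$, and that $P$ has an abelian subgroup $T$ of index $p$. Set $Z=Z(P)$.

We claim that $|T:Z|\ge p^2$, so that $T$ is unique. Otherwise each essential subgroup $Q$ is abelian of index $p$, and $O^{p'}(\mathrm{Aut}_{\mathcal F}(Q))\cong SL_2(p)$ centralizes a complement to $[P,P]$ in $Z$. The central involutions of these groups extend to $P$. They all invert $[P,P]$ and centralize $Z/[P,P]$, so they agree on $Z$ by coprime action. The complement is therefore independent of $Q$, and so normal in $\mathcal F$, a contradiction.

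The following facts are taken from [31, §2] and [7, §2].

- There are essential subgroups $Q\ne T$, and they form at most $p$ classes.
- Each has the form $Z\langle y\rangle$ or $Z_2(P)\langle y\rangle$, with $y\notin T$.
- The group $O^{p'}(\mathrm{Out}_{\mathcal F}(Q))\cong SL_2(p)$ centralizes a subgroup $Z_Q\le Z$, and $Q/Z_Q$ is its natural module. We have $|Z:Z_Q|=p$ for the first form and $Z_Q=Z$ for the second.
- A split torus of this $SL_2(p)$ extends to $P$ and acts faithfully on $P/T$.

Apart from $T$ and $P$, these are the only radical selfcentralizing subgroups of $\mathcal F$, or of $C_{\mathcal F}(u)$ for $u\in Z$.

**Proposition 5.4.** *Assume that $O_p(\mathcal F)=1$. If $|P|=p^3$, then $\mathbf k(b)\le|P|$. If $p=3$, if $P$ is as in 5.3 and if $W=\mathrm{Aut}_{\mathcal F}(T)$ is solvable, then $\mathbf k(b)\le|P|/2$.*

**Proof:** In the first case $P$ is extraspecial of exponent $p$, and $j\ge2$ of its maximal subgroups are essential. We separate the terms of 1.2.1 according to the class of $u$.

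- The identity contributes at most $p^2-1+j(p-1)$.
- The unique class meeting $Z(P)\setminus\{1\}$ contributes at most $p+2$.
- The other classes contribute at most $(p+1-j)(p-1)^2$.

The total is less than $p^3$.

In the second case, let $b'$ be the block $e_T$ of $N_G(T,e_T)$. The terms of 1.2.1 with $Q\in\{T,P\}$ are the same for $b$ and $b'$. If $u$ is not conjugate into $T$, it lies in no essential subgroup. By Alperin's fusion theorem and compatibility, its terms are also the same for $b$ and $b'$.

The remaining terms have $Q\ne T$ essential and $u\in Z_Q$. The $3'$-group $\mathrm{Out}_{\mathcal F}(Q)/SL_2(3)$ acts on $Z_Q$ with a kernel of order at most $2$, and faithfully if $Z_Q=Z$. By [13], each class of subgroups $Q$ contributes at most $|Z|$. Thus $\mathbf k(b)\le\mathbf k(b')+3|Z|$.

By Clifford theory, $\mathbf k(b')\le\mathbf k(W,\mathrm{Irr}(T))$. A Hall $3'$-subgroup covers the $3$-regular classes of $W$, and contributes at most $|T|$. By 5.3, $W$ has one class of elements $v$ of order $3$. A Hall $3'$-subgroup $K$ of $C_W(v)$ acts faithfully on $\mathrm{Irr}(T)^v$, by Thompson's $A\times B$ lemma. So the $3$-singular classes contribute at most $\mathbf k(K,\mathrm{Irr}(T)^v)\le|Z|$. Altogether,
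$$\mathbf k(b)\le|T|+4|Z|\le\tfrac{13}{27}|P|.\qquad∎$$

**5.5.** Let $c$ be a block of a finite group $L$, with maximal pair $(P,e_P)$ and category $\mathcal F$. Let $A$ be the image of $\mathrm{Aut}(L)_c$ in $\mathrm{Out}(\mathcal OLc)$. Let $A_0\trianglelefteq A$ be the image of the automorphisms that centralize $P$ and fix $e_P$.

Set $E=\mathrm{Out}_{\mathcal F}(P)$, and let $\hat E\le\mathrm{Out}(P)$ be induced by the stabilizer of $(P,e_P)$ in $\mathrm{Aut}(L)$. By the Frattini argument, $A/A_0$ is a quotient of $\hat E/E$.

By [8, Corollary 12.6] (see [29]), there is an embedding $a\mapsto\omega_a$ of $A_0$ in $\mathrm{Hom}(E,k^*)$. For a $p'$-automorphism $a$, the kernel of $\omega_a$ is the stabilizer of a block of $C_L(P)\langle a\rangle$ covering $e_P$.

Let $E_0\le E$ be generated by the automorphisms that restrict, on some selfcentralizing $Q$, to an element of $O^{p'}(\mathrm{Aut}_{\mathcal F}(Q))$. We claim that every $\omega_a$ is trivial on $E_0$, so that
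$$|A|_{p'}\le|\hat E:E_0|_{p'}.\tag{5.5.1}$$

Indeed, let $\mathcal F'\subseteq\mathcal F$ be the category of a block of $L\rtimes\langle a\rangle$ covering $c$. The blocks of $C_L(Q)\langle a\rangle$ covering $e_Q$ form one orbit under the linear characters of $\langle a\rangle$. So $N_L(Q,e_Q)$ permutes them through an abelian $p'$-group, and $\mathcal F'$ contains $O^{p'}(\mathrm{Aut}_{\mathcal F}(Q))$. By the extension axiom, an $\mathcal F$-morphism belongs to $\mathcal F'$ as soon as its restriction to a selfcentralizing subgroup does. Hence $E_0\le\mathrm{Out}_{\mathcal F'}(P)=\ker\omega_a$.

Suppose that $P$ has a unique abelian subgroup $T$ of maximal order. Set $W=\mathrm{Aut}_{\mathcal F}(T)$ and $W_1=O^{p'}(W)$. Let $W_0$ be the product of $W_1$ with the image of $E_0$, and let $\hat W$ be induced by the stabilizer of $(T,e_T)$ in $\mathrm{Aut}(L)$. By the Frattini argument, the $\omega_a$ are characters of $W/W_0$, and
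$$|A|_{p'}\le|\hat W:W_0|_{p'}.\tag{5.5.2}$$

## 6. Blocks of quasi-simple groups

**Theorem 6.1.** *Let $c$ be a block of a quasi-simple group $L$, with $P\ne1$ and $O_p(\mathcal F)=1$. With the notation of 5.5, every $p'$-subgroup $A'$ of $A$ fulfills*
$$\mathbf k(A',\mathrm{Irr}(c))\le|P|\qquad\text{and}\qquad\mathbf k(A')\le|P|/p.$$

The proof occupies this section. Note that $P$ is not abelian and that $O_p(L)=1$. Except in 6.9, the second inequality will be evident from our bounds on $|A|_{p'}$.

**6.2.** Suppose that $A'$ is generated by the image of a $p'$-automorphism $a$. By Clifford theory, $\mathbf k(A',\mathrm{Irr}(c))$ is at most the number of characters in a block of $L\rtimes\langle a\rangle$ covering $c$. By Lemma 5.2, the category of this block has no nontrivial normal subgroup. So the bounds of Proposition 5.4 apply to $\mathbf k(A',\mathrm{Irr}(c))$ whenever $A'$ is cyclic.

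This settles the case $|P|=27$. Indeed, $E_0$ then contains two distinct reflections of $P/Z(P)$. Either $|E_0|\ge8$, or $E_0$ is a four-group, whose normalizer in $GL_2(3)$ has order $8$. So $|A|_{3'}\le2$ by 5.5.1.

**6.3.** Set $S=L/Z(L)$, so that $\mathbf k(c)\le\mathbf k(S)$. If $S$ is of Lie type in characteristic $p$, then $P$ is a Sylow subgroup and 3.2.1 applies. For $U_3(3)$ we use $\mathbf k(c)=13$.

If $S$ is alternating, then $|A|\le2$, the block has weight $w\ge p$, and $|P|\ge p^{w+1}$. Its characters are labelled, up to $A$-conjugacy, by at most $p^w$ partitions or bar partitions [32]. So $\mathbf k(A',\mathrm{Irr}(c))\le2p^w$.

Let $S$ be sporadic or the Tits group, or let $c$ be a faithful block of an exceptional covering group in cross characteristic. In the last case, $p=3$ and $S$ is $S_6(2)$, $O_8^+(2)$, $U_6(2)$, $G_2(4)$, $F_4(2)$ or ${}^2E_6(2)$.

By [6], we always have $|A'|\le2$ and $|A'|\,\mathbf k(c)\le243$. If $|P|<243$, then $|P|\in\{27,81,125\}$ and 6.2 applies. Indeed, a group of order $81$ has an abelian subgroup $T$ of order $27$, and $W$ is then solvable.

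**6.4.** We may now assume that $L=\hat L/Z$. Here $\hat L=\mathbf G^F$ is simply connected over $\mathbb F_q$, with $p\nmid q$, and $Z=O_p(\hat L)$. Choose a regular embedding $\hat L\le\tilde L$ to which the automorphisms of $\hat L$ extend.

Let $\tilde c$ be a block of $\tilde L$ over $c$, with defect group $\tilde P$ and category $\tilde{\mathcal F}$. It lies in $\mathcal E_p(\tilde L,s)$ for a semisimple $p'$-element $s$. Let $\mathbf H$ be dual to the centralizer of $s$, and let $\mathbf M$ be dual to the smallest Levi subgroup containing this centralizer. We use two theorems.

- The block $\tilde c$ has the same number of characters and the same Frobenius category as a block of $\mathbf M^F$ in the series $s$ [2, Theorem 7.7].
- Suppose that $p$ is good for $\mathbf M$, and that $\mathbf M^F$ has no factor ${}^3D_4$ if $p=3$. Then the same holds for a unipotent block of $\mathbf H^F$ [10, Theorem 1.4]. We call this the *good case*.

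By Lemma 5.2,
$$Z(\tilde{\mathcal F})\cap\hat L=Z.\tag{6.4.1}$$
Call a rational factor *critical* if it has type $SL_w(\pm q')$ with $p$ dividing the order of its center. Each critical factor of $\mathbf M$ contributes an independent subgroup of order $p$ to 6.4.1. So there is at most one, and only if $L$ has type $A$ or $E_6$. In the good case, $\mathbf H$ and $\mathbf M$ have the same critical factors.

The group $\Lambda=\mathrm{Irr}(\tilde P/\tilde P\cap\hat L)$ acts on $\mathrm{Irr}(\tilde c)$, through multiplication by linear characters of $\tilde L$. Set
$$\rho=\frac{|Z|}{|\tilde P|}\sum_\chi|\Lambda_\chi|^2,$$
where $\chi$ runs over the characters of $\tilde c$ that are trivial on $Z$. If $Z=1$, then $\rho=\mathbf k(\tilde c)/|\tilde P|$. We claim that
$$\mathbf k(A',\mathrm{Irr}(c))\le|A|_{p'}\,\rho\,|P|.\tag{6.4.2}$$

Let $D\trianglelefteq A$ be induced by the diagonal automorphisms. An orbit $A'D/Y$ contributes at most $|A'D:Y||Y|_{p'}\le|A|_{p'}|O|_p$, where $O$ is a $D$-orbit inside it. Above $O$ lies a $\Lambda$-orbit of characters $\chi$ with $|\Lambda_\chi|\ge|O|_p$. As $|\tilde P|=|Z||\Lambda||P|$, the claim follows.

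It therefore suffices to prove that $|A|_{p'}\,\rho\le1$.

**6.5.** We collect the character counts. Set $\Pi(y)=\prod_{i\ge1}(1-y^i)^{-1}$, and let $f_w(x)$ be the coefficient of $y^w$ in $\prod_{i\ge0}\Pi(y^{p^i})^x$.

The quotient $f_w(x)/x^w$ does not increase with $x$, and it is at most $1$ for $x\ge p$. Expanding the series, and evaluating it at $y=1/2$ for large $w$, we find the following.

- For $p=3$: $f_2(3)=9$, $f_4(3)=60$, $f_5(3)=135$, $f_6(3)=296$ and $f_3(9)=264$. Moreover, $f_w(x)\le0.41\,x^w$ for $w\ge6$.
- For $p=5$: $f_5(5)=511$, and $f_w(x)\le0.164\,x^w$ for $w\ge5$.

A unipotent block of weight $w$ of a general linear, unitary, symplectic or special orthogonal group has defect group $C_x\wr R$, with $R$ a Sylow $p$-subgroup of $S_w$. The automizer of the base group is $G(e,1,w)$ for some $e\mid p-1$, or $G(e,2,w)$ in the degenerate case of type $D$. In the first case, the number of characters is the coefficient of $y^w$ in
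$$\Pi(y)^{e+(x-1)/e}\prod_{i\ge1}\Pi(y^{p^i})^{(x-x/p)/e},$$
which is at most $f_w(x)$. In the second case it is at most twice this coefficient [26, §5]. For $x=3$ and $e=2$, the numbers are $23,54,117$ for $w=3,4,5$, and $42,81$ for $D_4,D_5$.

Call *ratio* the number of characters divided by the order of the defect group. For a noncritical classical factor with $w\ge p$, the ratio is at most
$$\begin{array}{ll}23/81&\text{if }p=3,\ w\le5,\\ 0.092&\text{if }p=3,\ w\ge6,\\ 0.033\ \ (0.066\text{ in the degenerate case})&\text{if }p=5.\end{array}\tag{6.5.1}$$

For an exceptional factor we count the whole series $\mathcal E_p(\,\cdot\,,1)$. It is labelled by the pairs $(t,\psi)$, where $t$ is a $p$-element of the dual group, up to conjugacy, and $\psi$ is a unipotent character of its centralizer.

The number of classes of elements $t$ is the average of $|\mathbf T_v^F|_p$ over the Weyl group. Suppose that the group is split and that $x=(q-1)_p>1$; the Ennola dual case is the same. If the fixed space of $v$ has codimension $i$, then
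$$|\mathbf T_v^F|_p\le x^{\mathrm{rank}-i}\,p^{\lfloor i/(p-1)\rfloor}.$$
The number of such $v$ is the coefficient of $y^i$ in $\prod(1+m_jy)$, where the $m_j$ are the exponents. In types $E_6,E_7,E_8$ there are at most $30,76,166$ choices for $\psi$. Dividing by the order of a Sylow subgroup, we get these upper bounds.
$$\begin{array}{c|ccc}&E_6&E_7&E_8\\\hline p=3&0.024&0.043&0.02\\ p=5&0.038&0.025&0.003\end{array}\tag{6.5.2}$$

**6.6.** *The good case without a critical factor.* By [5, Theorem 17.7], $\tilde{\mathcal F}$ is the direct product of a central subgroup $Y$ with the categories $\mathcal F_1,\dots,\mathcal F_n$ of unipotent blocks of positive defect of simple factors. By Lemma 5.2, $Y\cap\hat L=Z$ and $O_p(\mathcal F_j)=1$.

The group $\mathrm{Irr}(Y)$ acts freely on $\mathrm{Irr}(\tilde c)$ by the Broué–Puig construction, since no character vanishes on a major subsection. Hence $P=\prod P_j$ and $\rho=\prod\rho_j$, where $\rho_j$ is the ratio of the $j$-th block.

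Let $T=\prod T_j$ be the toral part of $P$, and let $\tilde W=\prod\tilde W_j$ be its automizer in $\tilde{\mathcal F}$. On a fully normalized subgroup of $P$, the automizers in $\mathcal F$ and $\tilde{\mathcal F}$ normalize each other and share a Sylow $p$-subgroup. So they have the same subgroup $O^{p'}$.

The group $\hat W$ normalizes $\tilde W$, and induces a permutation group $\Gamma$ on the $n$ factors. Let $N_j$ be the normalizer of $\tilde W_j$ in $GL(\Omega_1(T_j))$. For each of these irreducible reflection groups,
$$|N_j:O^{p'}(\tilde W_j)|_{p'}\le2(p-1).$$

If $n\ge3$, then $L$ is classical of rank greater than $4$. The blocks of $C_{\tilde L}(T)$ covering $e_T$ differ by linear characters. So $\hat W/\tilde W$, and hence $\Gamma$, has an abelian normal subgroup of order dividing $|Z(\hat L)|$ with abelian quotient. An abelian quotient of a subgroup of $S_n$ has order at most $3^{n/3}$ [23]. Therefore
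$$|\Gamma|\le3^{2n/3},\qquad\text{and}\qquad|\Gamma|\le4\cdot3^{n/3}\ \text{ unless $L$ has type }A.$$

Let $p=5$. At most two factors are degenerate. So 5.5.2, 6.5.1 and 6.5.2 give
$$|A|_{5'}\,\rho\le\min(n!,3^{2n/3})\cdot0.528^{\min(n,2)}\cdot0.304^{\max(n-2,0)}<1.$$

Let $p=3$, and consider a factor of weight at most $5$. The involution given by 5.3 inverts $P_j/T_j$ and centralizes $Z(P_j)$ modulo $[P_j,P_j]$. No element of $O^{3'}(\tilde W_j)$ does this. So this factor contributes at most $2$, rather than $4$, to 5.5.2. Therefore
$$|A|_{3'}\,\rho\le|\Gamma|_{3'}\,(46/81)^n.$$

This is less than $1$ for $n\le4$. Outside type $A$ it is also less than $1$ for $n\ge5$: we have $|\Gamma|_{3'}\le16$ for $n\le6$, and $|\Gamma|\le4\cdot3^{n/3}$ suffices for $n\ge7$.

In type $A$ with $n\ge5$, equation 6.4.1 forces $\tilde W_j=G(2,1,w_j)=N_j$ for all $j$. As $\tilde W/W_1$ is elementary abelian and the diagonal automorphisms form a cyclic group, $|\tilde W:W\cap\tilde W|\le2$. The restrictions of the $\omega_a$ to $W\cap\tilde W$ form an elementary abelian section of $\mathrm{Out}(L)$, of order at most $8$. Thus
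$$|A|_{3'}\,\rho\le16\,|\Gamma|_{3'}\,(23/81)^n<1,$$
where we use $|\Gamma|_{3'}\le20$ for $n=5$.

**6.7.** *Type $A$ with a critical factor.* By 6.4.1, $\mathbf H^F$ is a single group $GL_w(\pm q')$, with $p\mid w$. Set $m=w_p$.

Multiplying $t$ by a scalar multiplies $\det t$ by a $w$-th power. It follows that $|\Lambda_\chi|\le m$. It also follows that, in each orbit of the scalars, the proportion of characters trivial on $Z$ is at most $m/|Z|$. At most $f_{w/p}(x)$ pairs $(t,\psi)$ are fixed by a scalar of order $p$. Hence
$$\rho\le\frac{m\big(f_w(x)+(m^2-1)f_{w/p}(x)\big)}{x^w\,(w!)_p}.$$

If $w\ge5$, then $W_1=A_w$ and $|A|_{p'}\le2(p-1)$. For $w\ge6$ we get $\rho\le0.17$ if $p=3$, and $\rho\le0.07$ if $p=5$, which suffices. For $w=p=5$ we get $\rho\le0.21$. Here 5.3 gives $W_0\neq W_1$, so $|A|_{5'}\le4$.

If $w=3$ and $|P|>27$, then $P$ has two generators and a characteristic maximal subgroup $T$. So $|\hat E|_{3'}\le4$, while $E_0\ne1$ by 5.3. Thus $|A'|\le2$, and 6.2 applies.

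**6.8.** In the remaining cases $\mathbf G$ is exceptional. Let $e$ be the order of $q$ modulo $p$. We use the following description from [9, Théorème A], [20, Theorem 1.2] and [21], together with their tables.

The block $\tilde c$ is labelled by a unipotent $e$-cuspidal pair of $\mathbf H$. Its defect group is an extension of the $p$-part of the center of the corresponding Levi subgroup by a Sylow $p$-subgroup of the relative Weyl group $\tilde W$. The group $\tilde W$ is the automizer of this abelian subgroup.

By Jordan decomposition, $\mathbf k(\tilde c)\le|\mathcal E_p(\mathbf H^F,1)|$. We write $N$ for the normalizer of $\tilde W$ in $GL(\Omega_1(T))$.

Let $p=5$. Then $L=E_8(q)$, the element $s$ is isolated, $W=\tilde W$, and $A$ is cyclic. If $e\le2$, then $W$ has type $E_8$, $D_8$, $A_8$, $E_7A_1$, $E_6A_2$, $D_5A_3$, $A_7A_1$ or $A_5A_2A_1$, and $|P|=|\mathbf H^F|_5$. By 6.5, $\rho\le0.07$. As $|A_0|\le2$ and $N/W$ has exponent dividing $4$, we have $|A|_{5'}\le8$.

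If $e=4$, then $s=1$, $W=N=G_{31}$, $|P|=5x^4$ and $|A|_{5'}\le2$. The number of classes of $5$-elements is
$$\frac{(x+7)(x+11)(x+19)(x+23)}{46080}+\frac15.$$
So $\rho\le3\cdot166/3125<1/2$.

**6.9.** Let $p=3$, and assume that $9\nmid|\tilde W|$. This includes the types $G_2$, ${}^3D_4$ and ${}^2F_4$. The tables show that, outside the case 6.6, the group $\tilde W$ is solvable. Hence so is $W$.

We may assume that $|P|>27$. The group $A'$ has a cyclic subgroup of index at most $2$. So 2.1.4, 6.2 and Proposition 5.4 give $\mathbf k(A',\mathrm{Irr}(c))\le|P|$.

For the second inequality, note that $\tilde W$ is generated by reflections of order $2$. The group $W$ differs from it by an extension of degree at most $3$, or by passing to a subgroup of index $2$. So its linear $3'$-characters have order dividing $4$, and $|A_0|\le8$.

By 5.3, $A'A_0/A_0$ is a quotient of a $3'$-subgroup of $C_{\hat E}(P/T)$. This subgroup is faithful on $Z(P)$, by Thompson's lemma. By [13], $\mathbf k(A')\le8|Z(P)|\le|T|$.

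**6.10.** Finally, let $p=3$ and $9\mid|\tilde W|$. We describe the case $e=1$; the case $e=2$ is its Ennola dual.

By 6.4.1, either $\mathbf M$ has type $A_5$ in $E_6$, or $\mathbf M$ has a factor of type $F_4$ or $E_n$. The tables then leave two possibilities. The first is the unipotent block of $E_8(q)$ attached to the cuspidal character of $D_4$. In the second, $|\tilde P|=|\mathbf H^F|_3$ and $\mathbf H$ has one of the types
$$F_4,\ {}^2E_6(A_1),\ E_6,\ A_5(A_1),\ E_7(A_1),\ E_8,\ D_6A_1,\ D_8,\ A_7(A_1),\ D_5A_3,\ A_4^2,\ A_3^2A_1.$$
A factor in parentheses is optional.

We first bound $|A|_{3'}$.

- If $L$ has type $F_4$ or $E_8$, then $A$ is cyclic, $W=\tilde W$ and $|A_0|\le2$. The exponent of $N/W$ divides $4$, so $|A|_{3'}\le8$. If $W$ has type $F_4$, then $|N:W|=2$ and $|A|_{3'}\le4$.
- If $L$ has type $E_6$, ${}^2E_6$ or $E_7$, we use $|A|_{3'}\le|N:W_1|_{3'}$. This index is $4$ for $\mathbf H$ of type $E_6$, and at most $8$ in the other cases, except for $A_3^2A_1$.
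- For $A_3^2A_1$ in $E_7$, the cuspidal Levi subgroup is a torus. Hence $\tilde W\le W\le N=\tilde W\rtimes D_8$, where $D_8$ is here the dihedral group of order $8$, and $|W:\tilde W|\le2$. Since $A$ is abelian on two generators, $|A|_{3'}\le4\cdot4$.

By 6.5, $\rho\le(60/243)^2<1/16$ for $A_3^2A_1$. Also $\rho\le1/8$ for each of the types from $E_7(A_1)$ to $A_4^2$. Four cases remain.

*Types $F_4$ and ${}^2E_6(A_1)$.* A Sylow subgroup of the exceptional factor has order $9x^4$. Its number of classes of $3$-elements is at most
$$h(x)=\frac{(x+1)(x+5)(x+7)(x+11)+128(x^2+3x+1)}{1152},\qquad h(3)=6.$$
A proper centralizer has at most $12$ unipotent characters. So $\rho\le(37+60)/729<1/4$ for $F_4$, and $\rho\le(30+60)/729<1/8$ for ${}^2E_6$.

*The block of $E_8(q)$ attached to $D_4$.* Here $W$ has type $F_4$ and $|P|=9x^4$. By [9, Théorème B], the character $(t,\psi)$ lies in the principal block if $\psi$ lies in the principal series. So, for a character of $c$, the centralizer of $t$ contains a Levi subgroup of type $D_4$, and $t$ lies in the center of this subgroup. This gives at most $h(x)$ classes.

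The number of $\psi$ outside the principal series is $54$ for $t=1$, and at most $16$ otherwise. Hence $\rho\le134/729<1/4$.

*Type $E_6$.* Here $L$ has type $E_6$, and we compute $\rho$ in the adjoint group, where $|\Lambda|=3$. By 6.5.2, $\rho\le9\cdot0.024<1/4$.

*Type $A_5(A_1)$.* We again use the adjoint group of type $E_6$, so we count the pairs $(t,\psi)$ with $t\in SL_6(q)$. Let $\zeta$ be a linear character of $3$-power order, and consider the sum of $\zeta(\det t)$ over all the pairs for $GL_6(q)$.

This sum vanishes if $\zeta^3\ne1$. If $\zeta$ has order $3$, it is the coefficient of $y^6$ in a series dominated, up to that degree, by $\Pi(y^3)^{2x}$. Moreover, at most $3f_2(x)/x$ pairs of determinant $1$ are fixed by $\Lambda$. Hence
$$\rho\le\frac{f_6(x)+2x(2x+3)+24f_2(x)}{9x^6}\le\frac{566}{6561}<\frac18.$$
This completes the proof of Theorem 6.1. ∎

## 7. Proof of Theorem 1.3

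**Lemma 7.1.** *Let $Z$ be a central $p$-subgroup of $G$, and let $\zeta\in\mathrm{Irr}(Z)$. A block of $G$ has at most as many characters over $\zeta$ as over the trivial character.*

**Proof:** Decompose the span of these characters by Brauer's second main theorem. The summands are indexed by the classes of $p$-elements $uZ$ of $G/Z$.

Let $C$ be the inverse image of $C_{G/Z}(uZ)$. It permutes the irreducible Brauer characters of $C_G(u)$ associated with the block. The summand at $uZ$ is the part of this permutation module on which $C$ acts by the linear character $y\mapsto\zeta([u,y])$. Its dimension is at most the number of orbits, with equality if $\zeta=1$. ∎

**7.2.** Choose a counterexample $(G,b)$ with $|G:Z_0|$ minimal, where $Z_0=O_{p'}(Z(G))$, and then with $|E(G)|$ minimal. By Fong's two reductions, $b$ covers a unique block of each normal subgroup, and this block has defect zero only for the subgroups of $Z_0$. By Lemma 5.1, $O_p(\mathcal F)$ is normal in $G$.

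We claim that $Z=O_p(E(G))$ is trivial. The idempotent $b$ is a block of $C_G(Z)$. Its image $b^*$ in the group algebra of $C_G(Z)/Z$ is a block of $G^*=Z\rtimes(G/Z)$, with a defect group of order $|P|$.

Clifford theory over $Z$, and Lemma 7.1 applied to each $G_\zeta/\ker\zeta$, give $\mathbf k(b)\le\mathbf k(b^*)$. Since $|G^*|=|G|$ and $E(G^*)\cong E(G)/Z$, the claim follows from minimality.

If $E(G)=1$, then $F^*(G)=Z_0\times O_p(G)$. So $P$ is a Sylow subgroup, and $\mathbf k(b)\le\mathbf k(G/Z_0)\le|P|$ by Theorem 1.5.

Hence $G$ has components $L_1,\dots,L_n$, with $n\ge1$. Set $N=E(G)Z_0$. Let $c$ and $c_i$ be the blocks of $N$ and $L_i$ below $b$, with defect groups $Q=\prod Q_i$ and $Q_i\neq1$. Then $\mathcal ONc=\bigotimes\mathcal OL_ic_i$. Applying Lemma 5.2 twice, we see that each $c_i$ fulfills the hypotheses of Theorem 6.1.

**7.3.** Let $K\ge N$ be the group of elements of $G$ that induce inner automorphisms of $\mathcal ONc$. By [8] (see [29, §3]), $b$ is the unique block covering a block of $K$, and the latter is $G$-stable. So $b$ is itself a block $b_K$ of $K$, with defect group $P\cap K$, and $|P:P\cap K|=|G:K|_p$.

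*We claim that at most $|P\cap K:Q|$ characters of $b_K$ lie over any $\theta\in\mathrm{Irr}(c)$.*

Set $\mathcal Z=Z(\mathcal ONc)$ and $\mathcal C=(\mathcal OKc)^N$. Then $\mathcal C$ is a twisted group algebra of $K/N$ over the complete local ring $\mathcal Z$, and
$$\mathcal OKc=\mathcal ONc\otimes_{\mathcal Z}\mathcal C.$$
The image $\bar b$ of $b$ in $\mathcal C\otimes_{\mathcal Z}k$ is a block of a central $p'$-extension of $K/N$. Let $R$ be its defect group. By minimality, $\mathbf k(\bar b)\le|R|$.

The tensor product of simple modules of height zero in $c$ and in $\bar b$ is a module in $b_K$. Its dimension is therefore divisible by $|K:P\cap K|_p$, which gives $|R|\le|P\cap K:Q|$.

Specializing $\mathcal Z$ by the central character of $\theta$ turns $\mathcal C$ into a twisted group $\mathcal O$-algebra with the same reduction. So the characters of $b_K$ over $\theta$ correspond to those characters of a block dominating $\bar b$ that lie over a fixed character of a central $p$-subgroup. By Lemma 7.1 there are at most $\mathbf k(\bar b)$ of them, which proves the claim.

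**7.4.** Set $H=G/K$. By Clifford theory and 7.3,
$$\mathbf k(b)\le\mathbf k(H,\mathrm{Irr}(b_K))\le|P\cap K:Q|\cdot\mathbf k\Big(H,\prod_i\mathrm{Irr}(c_i)\Big).$$

The group $K$ fixes every character of $c$, so it normalizes each $L_i$. A tensor product of automorphisms is inner exactly when each of them is. We are therefore in the situation of 2.3, where $T$ is the group induced on the components and $H_i$ is a subgroup of the solvable group $A$ attached to $c_i$.

Apply Theorem 6.1 to Hall $p'$-subgroups and use 2.1.4. This shows that the hypotheses of Lemma 2.4(i) hold with $\theta_i=|Q_i|$. By Theorem 1.5, $\mathbf k(T,\mathbb F_p^n)\le p^n|T|_p$. So 2.3.3 gives
$$\mathbf k(b)\le|P\cap K:Q|\cdot|Q|\cdot|H|_p=|P|,$$
a contradiction. ∎
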